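\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{restatemain}{Theorem \ref{thm:main}}
\newtheorem*{restatehandles}{Theorem \ref{thm:handles}}
\newtheorem*{restatecriterion}{Theorem \ref{thm:criterion}}
\newtheorem*{restatefamily}{Corollary \ref{cor:family}}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}

\title{Realizing simply connected manifolds as contact type hypersurfaces}
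\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $n\geq 3$, every closed simply connected hypersurface in $\RR^{2n}$ is smoothly isotopic to a hypersurface of restricted contact type. This answers a question of Mark and Tosun for all simply connected manifolds. The isotopy comes from an $h$-principle for convex domains: in an exact symplectic manifold of dimension $2n\geq 6$, any domain whose handles have index at most $2n-3$ is isotopic to a Liouville subdomain. We replace each handle by a thin neighbourhood of a codimension two Liouville cobordism whose concave end is overtwisted. As a corollary, for every $n\geq 4$ we obtain infinitely many contact type hypersurfaces in $\RR^{2n}$ which admit no Stein fillable contact structure.
\end{abstract}

\maketitle

\section{Introduction}

Weinstein \cite{Wei79} introduced hypersurfaces of contact type as a symplectically invariant class of energy levels which ought to carry periodic orbits, and Viterbo \cite{Vit87} proved that in $\RR^{2n}$ they do. This paper is about the shapes that such hypersurfaces can have.

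Let $(X,\omega)$ be a symplectic manifold. A primitive $\lambda$ of $\omega$ determines a \emph{Liouville vector field} $Z_\lambda$ by $\iota_{Z_\lambda}\omega=\lambda$. By a \emph{domain} we mean a compact codimension zero submanifold of $X$ with smooth boundary.

\begin{dfn}
A closed hypersurface $Y\subset X$ is of \emph{contact type} if it is transverse to $Z_\lambda$ for some primitive $\lambda$ defined near $Y$. It is of \emph{restricted contact type} if $\lambda$ can be defined on all of $X$.
\end{dfn}

\begin{dfn}
Let $\lambda$ be a primitive of $\omega$ on $X$. A domain $W\subset X$ is \emph{$\lambda$-convex} if $Z_\lambda$ points transversely out of $W$ along $\partial W$. It is a \emph{Liouville subdomain} of $(X,\lambda)$ if it is $(\lambda+dG)$-convex for some compactly supported function $G$.
\end{dfn}

Mark and Tosun \cite{MT22} raised the following problem.

\begin{quest}\label{mainquestion}
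Which closed oriented manifolds are diffeomorphic to a contact type hypersurface of the standard symplectic $\RR^{2n}$?
\end{quest}

When $n=2$, a smooth embedding is not enough. Nemirovski and Siegel \cite{NS16} gave the first example, and Mark and Tosun \cite{MT22} excluded all positively oriented Brieskorn homology spheres. Wu \cite{Wu22} connected the question to Lagrangian concordance: the cyclic branched covers of a knot which is Lagrangian concordant both to and from the standard unknot are contact type hypersurfaces in $\RR^4$. She then used symplectic homology to exclude an infinite family of contact structures on double covers of $3$-braid closures.

When $n\geq 3$, the strongest general existence result is due to Cieliebak and Eliashberg \cite{CE15} and rests on the Lagrangian caps of Eliashberg and Murphy \cite{EM13}. It says that a domain in $\RR^{2n}$ whose handles have index at most $n$ is isotopic to a Weinstein subdomain. No Weinstein domain can go past this bound. Liouville domains with homology above the middle dimension come from special constructions \cite{McD91,MNW13}, and their products with a disk can be embedded using a theorem of Gromov, compare \cite{EOY21}. This gives particular examples, but it does not apply to a hypersurface given in advance.

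Our main result is that for simply connected hypersurfaces there is no obstruction at all, even if the isotopy class is prescribed.

\begin{thm}\label{thm:main}
Let $n\geq 3$. Every closed simply connected hypersurface in $\RR^{2n}$ is smoothly isotopic to a hypersurface of restricted contact type. The same holds in the completion of any connected Weinstein domain of dimension $2n$.
\end{thm}

A reflection of $\RR^{2n}$ reverses the orientation that a hypersurface inherits from the domain it bounds. So Theorem \ref{thm:main} settles Question \ref{mainquestion} in the simply connected case: \emph{a closed, oriented, simply connected $(2n-1)$-manifold is a contact type hypersurface in $\RR^{2n}$ if and only if it embeds smoothly in $\RR^{2n}$.} For $n=2$ the only such manifold is $S^3$, and for $n=3$ the statement follows from \cite{CE15}. The cases $n\geq4$ are new.

We deduce Theorem \ref{thm:main} from an embedding theorem which raises the bound on the index from $n$ to $2n-3$. It allows any fundamental group and any exact ambient manifold.

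\begin{thm}\label{thm:handles}
Let $(X,d\lambda)$ be an exact symplectic manifold of dimension $2n\geq 6$, and let $W\subset X$ be a domain which has a handle decomposition with all indices at most $2n-3$. Then $W$ is isotopic to a Liouville subdomain of $(X,\lambda)$.
\end{thm}

In an arbitrary symplectic manifold, this gives a cohomological criterion.

\begin{thm}\label{thm:criterion}
Let $W$ be a connected domain with nonempty boundary in a symplectic manifold $(X,\omega)$ of dimension at least $6$, and suppose that the pair $(W,\partial W)$ is $2$-connected. Then $\partial W$ is isotopic to a contact type hypersurface if and only if $\omega|_{\partial W}$ is exact.
\end{thm}

The core of a handle of index greater than $n$ cannot be isotropic, so Weinstein's model is not available. We instead place the core inside a cobordism $E$ of codimension two, whose lower end $C$ lies in the convex boundary constructed so far. By a theorem of Casals, Pancholi and Presas \cite{CPP21}, we can make $C$ an \emph{overtwisted} contact submanifold, even though the ambient contact manifold is fillable. A theorem of Eliashberg and Murphy \cite{EM23} then gives $E$ a Liouville structure, whatever its topology. Gromov's $h$-principle \cite{Gro86} moves $E$ so that this structure is induced by the ambient form, and a thin tube around $E$ is the handle we want.

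Thickening a lower dimensional Weinstein cobordism along a contact submanifold is a known device, see \cite{NvK07,CPS16}, and Avdek \cite{Avd21} attached handles modelled on general Liouville domains. The observation used here is that the thickening works for any Liouville cobordism and needs only an arbitrarily thin neighbourhood of $C$. Thinness matters, since large neighbourhoods of overtwisted submanifolds are overtwisted \cite{CMP19}.

Finally, Theorem \ref{thm:main} produces hypersurfaces which cannot be reached by Weinstein or pseudoconvex methods, whichever embedding one chooses.

\begin{cor}\label{cor:family}
For every $n\geq 4$ there are infinitely many pairwise non-homeomorphic simply connected hypersurfaces of restricted contact type in $\RR^{2n}$ whose underlying manifolds admit no Stein fillable contact structure.
\end{cor}

We do not treat handles of index $2n-2$, so we do not settle Question \ref{mainquestion} for all fundamental groups. See Remark \ref{remark:top}.

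\subsection*{Structure of the paper}
In Section \ref{sec:thickening}, we replace a handle by a thickened cobordism and give a condition for the result to be convex. In Section \ref{sec:overtwisted}, we make the lower end of the cobordism overtwisted and find a Liouville form on the cobordism. In Section \ref{sec:embedding}, we move the cobordism so that it inherits this form. In Section \ref{sec:main}, we prove the results stated above.

\section{Thickening a cobordism of codimension two}\label{sec:thickening}

In Sections \ref{sec:thickening}--\ref{sec:embedding} we fix the following notation. The manifold $X$ has dimension $2n\geq 6$ and no boundary, $\omega=d\lambda$ is a symplectic form on $X$, and $W_0\subset X$ is a $\lambda$-convex domain. We put $Y=\partial W_0$ and $\alpha=\lambda|_Y$. The flow of $Z_\lambda$ identifies a neighbourhood of $Y$ with a neighbourhood of $\{0\}\times Y$ in $\RR_s\times Y$, so that $\lambda=e^s\alpha$. Contact structures are cooriented. On $\CC$, with coordinate $u+iv$, we use the form
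$$\lambda_0=\tfrac12(u\,dv-v\,du),$$
and $D_\epsilon\subset\CC$ is the closed disk of radius $\epsilon$.

\begin{dfn}
A \emph{cobordism} is a compact connected $(2n-2)$-manifold $E$ with $\partial E=C\sqcup\partial_+E$, where both parts are nonempty, together with a collar $[0,1)_s\times C$. A \emph{Liouville form} on $E$ is a $1$-form $\mu$ such that $d\mu$ is symplectic and $Z_\mu$ points transversely inward along $C$ and outward along $\partial_+E$.
\end{dfn}

\begin{dfn}
An embedding $f:E\to X\setminus\Int W_0$ of a cobordism is \emph{admissible} if $f^{-1}(Y)=C$, if $f(s,c)=(s,f(c))$ for small $s$, and if the normal bundle of $f$ is trivial. We write $W_0(f)$ for the union of $W_0$ and a thin tube $f(E)\times D^2$, with corners rounded.
\end{dfn}

An isotopy through admissible embeddings will be called admissible. By isotopy extension and uniqueness of tubular neighbourhoods, it does not change the isotopy class of $W_0(f)$.

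\begin{lemma}\label{lem:handle}
Suppose that $W_1\subset X$ is obtained from $W_0$ by attaching a handle of index $k$, where $1\leq k\leq 2n-3$. Then $W_1$ is isotopic to $W_0(f)$ for some admissible embedding $f$.
\end{lemma}

\begin{proof}
Put $m=2n-2-k\geq 1$ and write the handle as $D^k\times D^{m+2}$. After an isotopy, we may assume that near $Y$ the radial segments of the disks $D^k\times\{x\}$ are flow lines of $Z_\lambda$. Choose a round sphere $S^m$ in the interior of $D^{m+2}$, with hemispheres $D^m_\pm$. Let $D'\subset D^k$ be a slightly smaller concentric disk, and let
$$E=(D^k\times S^m)\setminus\Int(D'\times D^m_-),$$
with corners rounded. This is a cobordism from $C=S^{k-1}\times S^m$ to a sphere. It is connected because $m\geq1$, and its inclusion $f$ is admissible.

The manifold $E$ is the union of a collar of $C$ with $D'\times D^m_+$. Adding the thickened collar to $W_0$ does not change the isotopy class of $W_0$. The rest of the tube is the $k$-handle $D'\times(D^m_+\times D^2)$, whose core extends through the collar to a disk $D^k\times\{x\}$. Thus $W_0(f)$ and $W_1$ are both isotopic to a regular neighbourhood of $W_0\cup(D^k\times\{x\})$.
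\end{proof}

\begin{prop}\label{prop:convex}
Let $f:E\to X$ be admissible. Suppose that $f^*\lambda=\mu+dg$, where $\mu$ is a Liouville form on $E$ and $g$ vanishes near $C$. Then the tube can be chosen so that $W_0(f)$ is a Liouville subdomain of $(X,\lambda)$.
\end{prop}

\begin{proof}
Near $C$ we have $\mu=e^s\alpha_C$, where $\alpha_C=(f|_C)^*\alpha$. Since $d\mu$ is symplectic, $\alpha_C$ is a contact form. For small $\delta>0$, prolong $E$ to
$$E'=([-\delta,0]\times C)\cup E,$$
and extend $f$, $\mu$ and $g$ by $f(s,c)=(s,f(c))$, $\mu=e^s\alpha_C$ and $g=0$.

The symplectic normal bundle of $f(E')$ has rank two and is trivial as a real bundle, so it is symplectically trivial. Fix a trivialization. Along $C$ it trivializes the symplectic normal bundle of the contact submanifold $f(C)\subset Y$. By the contact neighbourhood theorem \cite[Theorem 2.5.15]{Gei08}, $f|_C$ extends to a contactomorphism from a neighbourhood of $C\times\{0\}$ in $(C\times\CC,\ker(\alpha_C+\lambda_0))$ to an open subset of $Y$, inducing this trivialization up to homotopy.

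A contactomorphism lifts to a map of symplectizations which preserves their primitives. Rescaling the $\CC$ factor by $e^{s/2}$ identifies the symplectization of $C\times\CC$ with $(\RR\times C\times\CC,\ e^s\alpha_C+\lambda_0)$. We therefore get an embedding $\Psi$ of a neighbourhood of $[-\delta,\delta]\times C\times\{0\}$ into $X$ which extends $f$ and satisfies
$$\Psi^*\lambda=\mu+\lambda_0.$$
By the relative symplectic neighbourhood theorem, after decreasing $\delta$ we can extend $\Psi$ to a symplectic embedding
$$\Psi:(E'\times D_\epsilon,\ d\mu+d\lambda_0)\to(X,\omega)$$
which equals $f$ on $E'\times\{0\}$, for some $\epsilon>0$.

The form $\Psi^*\lambda-\mu-\lambda_0$ is closed, vanishes over $[-\delta,\delta]\times C$, and restricts to $dg$ on $E'\times\{0\}$. Hence it is the differential of a function which extends $g$ and, after decreasing $\delta$ again, vanishes over $[-\delta,\delta]\times C$. For small $\epsilon$, the rest of the tube is at positive distance from $W_0$. So this function is $G\circ\Psi$ for a compactly supported $G:X\to\RR$ which vanishes near $W_0$.

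Let $\lambda'=\lambda-dG$. Near $W_0$ we have $Z_{\lambda'}=Z_\lambda$, and on the tube we have
$$Z_{\lambda'}=Z_\mu+\tfrac12(u\,\partial_u+v\,\partial_v).$$
This vector field points out of the tube along the faces $E'\times\partial D_\epsilon$ and $\partial_+E\times D_\epsilon$. For small $\epsilon$, the remaining face $\{-\delta\}\times C\times D_\epsilon$ lies in the interior of $W_0$, and $E'\times\partial D_\epsilon$ is transverse to $Y$. Thus $Z_{\lambda'}$ points outward along every face of $W_0\cup\Psi(E'\times D_\epsilon)$.

Near a corner, this union has the form $\{\max(\phi_1,\phi_2)\leq0\}$ or $\{\min(\phi_1,\phi_2)\leq0\}$, where $d\phi_i(Z_{\lambda'})>0$. The differential of a regularized maximum or minimum is a convex combination of $d\phi_1$ and $d\phi_2$. Rounding the corners in this way gives a $\lambda'$-convex domain.
\end{proof}

In the next two sections we show that every admissible embedding satisfies the hypothesis of Proposition \ref{prop:convex} after an admissible isotopy.

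\section{Overtwisted ends and Liouville forms}\label{sec:overtwisted}

We begin by stating three theorems. An \emph{almost contact structure} on a $(2j-1)$-manifold $M$ is given by a $1$-form $a$ and a $2$-form $b$ with $a\wedge b^{j-1}\neq0$. Equivalently, $ds\wedge a+b$ is a nondegenerate form on $\RR\partial_s\oplus TM$. A contact form $a$ gives the pair $(a,da)$. We call a contact structure overtwisted if it is overtwisted on every component.

\begin{thm}[\cite{Eli89,BEM15}]\label{thm:BEM}
On a closed manifold of dimension at least $3$, every almost contact structure is homotopic to an overtwisted contact structure.
\end{thm}

A \emph{tangential homotopy} of an embedding $f:M\to N$ is a homotopy $F_t:TM\to TN$, $t\in[0,1]$, of fibrewise injective bundle maps covering $f$, with $F_0=df$. If $(M,\xi_M)$ and $(N,\xi_N)$ are contact manifolds, then $(f,F_t)$ is a \emph{formal isocontact embedding} when $F_1^{-1}(\xi_N)=\xi_M$ and $F_1$ preserves the coorientations and the conformal symplectic structures of the contact hyperplanes.

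\begin{thm}[\cite{CPP21}]\label{thm:CPP}
Let $(M,\xi_M)$ and $(N,\xi_N)$ be contact manifolds, with $M$ closed and $\dim N=\dim M+2\geq5$. Every formal isocontact embedding of $M$ in $N$ is joined, by a path of formal isocontact embeddings, to an isocontact embedding with its constant tangential homotopy.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{EM23}}]\label{thm:EM}
Let $E$ be a cobordism of dimension at least $4$, and let $\eta$ be a nondegenerate $2$-form on $E$. Suppose that $\eta=d(e^s\alpha_-)$ on a collar $[0,\epsilon)\times C$ and $\eta=d(e^s\alpha_+)$ on a collar $(-\epsilon,0]\times\partial_+E$, where $\xi_\pm=\ker\alpha_\pm$ are overtwisted. Then there is a Liouville form $\mu$ on $E$ which induces $\xi_\pm$ on the boundary. Moreover, $d\mu$ is homotopic to $\eta$ through nondegenerate forms whose restrictions to $\xi_\pm$ are positive multiples of $d\alpha_\pm|_{\xi_\pm}$.
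\end{thm}

There is no restriction on the handles of $E$ in Theorem \ref{thm:EM}. We first check that the formal data needed to apply these theorems always exist.

\begin{lemma}\label{lem:formal}
Let $f:E\to X$ be admissible. There are an overtwisted contact structure on $C$ and a tangential homotopy $F_t$ of $f$ such that:
\begin{enumerate}
\item $F_1^*\omega$ is nondegenerate, and
\item along $C$ we have $F_t=\id\o\mkern-2mu\vphantom{x}$\!\!
\end{enumerate}
\end{lemma}
```

The listing above breaks off at Lemma 3.4. The complete paper follows.

```latex
\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{restatemain}{Theorem \ref{thm:main}}
\newtheorem*{restatehandles}{Theorem \ref{thm:handles}}
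\newtheorem*{restatecriterion}{Theorem \ref{thm:criterion}}
\newtheorem*{restatefamily}{Corollary \ref{cor:family}}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}

\title{Realizing simply connected manifolds as contact type hypersurfaces}

\begin{document}

\begin{abstract}
We show that for $n\geq 3$, every closed simply connected hypersurface in $\RR^{2n}$ is smoothly isotopic to a hypersurface of restricted contact type. This answers a question of Mark and Tosun for all simply connected manifolds. The isotopy comes from an $h$-principle for convex domains: in an exact symplectic manifold of dimension $2n\geq 6$, any domain whose handles have index at most $2n-3$ is isotopic to a Liouville subdomain. We replace each handle by a thin neighbourhood of a codimension two Liouville cobordism whose concave end is overtwisted. As a corollary, for every $n\geq 4$ we obtain infinitely many contact type hypersurfaces in $\RR^{2n}$ which admit no Stein fillable contact structure.
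\end{abstract}

\maketitle

\section{Introduction}

Weinstein \cite{Wei79} introduced hypersurfaces of contact type as a symplectically invariant class of energy levels which ought to carry periodic orbits, and Viterbo \cite{Vit87} proved that in $\RR^{2n}$ they do. This paper is about the shapes that such hypersurfaces can have.

Let $(X,\omega)$ be a symplectic manifold. A primitive $\lambda$ of $\omega$ determines a \emph{Liouville vector field} $Z_\lambda$ by $\iota_{Z_\lambda}\omega=\lambda$. By a \emph{domain} we mean a compact codimension zero submanifold of $X$ with smooth boundary.

\begin{dfn}
A closed hypersurface $Y\subset X$ is of \emph{contact type} if it is transverse to $Z_\lambda$ for some primitive $\lambda$ defined near $Y$. It is of \emph{restricted contact type} if $\lambda$ can be defined on all of $X$.
\end{dfn}

\begin{dfn}
Let $\lambda$ be a primitive of $\omega$ on $X$. A domain $W\subset X$ is \emph{$\lambda$-convex} if $Z_\lambda$ points transversely out of $W$ along $\partial W$. It is a \emph{Liouville subdomain} of $(X,\lambda)$ if it is $(\lambda+dG)$-convex for some compactly supported function $G$.
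\end{dfn}

Mark and Tosun \cite{MT22} raised the following problem.

\begin{quest}\label{mainquestion}
Which closed oriented manifolds are diffeomorphic to a contact type hypersurface of the standard symplectic $\RR^{2n}$?
\end{quest}

When $n=2$, a smooth embedding is not enough. Nemirovski and Siegel \cite{NS16} gave the first example, and Mark and Tosun \cite{MT22} excluded all positively oriented Brieskorn homology spheres. Wu \cite{Wu22} connected the question to Lagrangian concordance: the cyclic branched covers of a knot which is Lagrangian concordant both to and from the standard unknot are contact type hypersurfaces in $\RR^4$. She then used symplectic homology to exclude an infinite family of contact structures on double covers of $3$-braid closures.

When $n\geq 3$, the strongest general existence result is due to Cieliebak and Eliashberg \cite{CE15} and rests on the Lagrangian caps of Eliashberg and Murphy \cite{EM13}. It says that a domain in $\RR^{2n}$ whose handles have index at most $n$ is isotopic to a Weinstein subdomain. No Weinstein domain can go past this bound. Liouville domains with homology above the middle dimension come from special constructions \cite{McD91,MNW13}, and under topological hypotheses their products with a disk can be embedded using a theorem of Gromov, compare \cite{EOY21}. This gives particular examples, but it does not apply to a hypersurface given in advance.

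Our main result is that for simply connected hypersurfaces there is no obstruction at all, even if the isotopy class is prescribed.

\begin{thm}\label{thm:main}
Let $n\geq 3$. Every closed simply connected hypersurface in $\RR^{2n}$ is smoothly isotopic to a hypersurface of restricted contact type. The same holds in the completion of any connected Weinstein domain of dimension $2n$.
\end{thm}

A reflection of $\RR^{2n}$ reverses the orientation that a hypersurface inherits from the domain it bounds. So Theorem \ref{thm:main} settles Question \ref{mainquestion} in the simply connected case: \emph{a closed, oriented, simply connected $(2n-1)$-manifold is a contact type hypersurface in $\RR^{2n}$ if and only if it embeds smoothly in $\RR^{2n}$.} For $n=2$ the only such manifold is $S^3$, and for $n=3$ the statement follows from \cite{CE15}. The cases $n\geq4$ are new.

We deduce Theorem \ref{thm:main} from an embedding theorem which raises the bound on the index from $n$ to $2n-3$. It allows any fundamental group and any exact ambient manifold.

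\begin{thm}\label{thm:handles}
Let $(X,d\lambda)$ be an exact symplectic manifold of dimension $2n\geq 6$, and let $W\subset X$ be a domain which has a handle decomposition with all indices at most $2n-3$. Then $W$ is isotopic to a Liouville subdomain of $(X,\lambda)$.
\end{thm}

In an arbitrary symplectic manifold, this gives a cohomological criterion.

\begin{thm}\label{thm:criterion}
Let $W$ be a connected domain with nonempty boundary in a symplectic manifold $(X,\omega)$ of dimension at least $6$, and suppose that the pair $(W,\partial W)$ is $2$-connected. Then $\partial W$ is isotopic to a contact type hypersurface if and only if $\omega|_{\partial W}$ is exact.
\end{thm}

The core of a handle of index greater than $n$ cannot be isotropic, so Weinstein's model is not available. We instead place the core inside a cobordism $E$ of codimension two, whose lower end $C$ lies in the convex boundary constructed so far. By a theorem of Casals, Pancholi and Presas \cite{CPP21}, we can make $C$ an \emph{overtwisted} contact submanifold, even though the ambient contact manifold is fillable. A theorem of Eliashberg and Murphy \cite{EM23} then gives $E$ a Liouville structure, whatever its topology. Gromov's $h$-principle \cite{Gro86} moves $E$ so that this structure is induced by the ambient form, and a thin tube around $E$ is the handle we want.

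Thickening a lower dimensional Weinstein cobordism along a contact submanifold is a known device, see \cite{NvK07,CPS14}, and Avdek \cite{Avd21} attached handles modelled on general Liouville domains. The observation used here is that the thickening works for any Liouville cobordism and needs only an arbitrarily thin neighbourhood of $C$. Thinness matters, since large neighbourhoods of overtwisted submanifolds are overtwisted \cite{CMP19}.

Finally, Theorem \ref{thm:main} produces hypersurfaces which cannot be reached by Weinstein or pseudoconvex methods, whichever embedding one chooses.

\begin{cor}\label{cor:family}
For every $n\geq 4$ there are infinitely many pairwise non-homeomorphic simply connected hypersurfaces of restricted contact type in $\RR^{2n}$ whose underlying manifolds admit no Stein fillable contact structure.
\end{cor}

We do not treat handles of index $2n-2$, so we do not settle Question \ref{mainquestion} for all fundamental groups. See Remark \ref{remark:top}.

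\subsection*{Structure of the paper}
In Section \ref{sec:thickening}, we replace a handle by a thickened cobordism and give a condition for the result to be convex. In Section \ref{sec:overtwisted}, we make the lower end of the cobordism overtwisted and find a Liouville form on the cobordism. In Section \ref{sec:embedding}, we move the cobordism so that it inherits this form. In Section \ref{sec:main}, we prove the results stated above.

\section{Thickening a cobordism of codimension two}\label{sec:thickening}

In Sections \ref{sec:thickening}--\ref{sec:embedding} we fix the following notation. The manifold $X$ has dimension $2n\geq 6$ and no boundary, $\omega=d\lambda$ is a symplectic form on $X$, and $W_0\subset X$ is a $\lambda$-convex domain. We put $Y=\partial W_0$ and $\alpha=\lambda|_Y$. The flow of $Z_\lambda$ identifies a neighbourhood of $Y$ with a neighbourhood of $\{0\}\times Y$ in $\RR_s\times Y$, so that $\lambda=e^s\alpha$. Contact structures are cooriented. On $\CC$, with coordinate $u+iv$, we use the form
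$$\lambda_0=\tfrac12(u\,dv-v\,du),$$
and $D_\epsilon\subset\CC$ is the closed disk of radius $\epsilon$.

\begin{dfn}
A \emph{cobordism} is a compact connected $(2n-2)$-manifold $E$ with $\partial E=C\sqcup\partial_+E$, where both parts are nonempty, together with a collar $[0,1)_s\times C$. A \emph{Liouville form} on $E$ is a $1$-form $\mu$ such that $d\mu$ is symplectic and $Z_\mu$ points transversely inward along $C$ and outward along $\partial_+E$.
\end{dfn}

\begin{dfn}
An embedding $f:E\to X\setminus\Int W_0$ of a cobordism is \emph{admissible} if $f^{-1}(Y)=C$, if $f(s,c)=(s,f(c))$ for small $s$, and if the normal bundle of $f$ is trivial. We write $W_0(f)$ for the union of $W_0$ and a thin tube $f(E)\times D^2$, with corners rounded.
\end{dfn}

An isotopy through admissible embeddings will be called admissible. By isotopy extension and uniqueness of tubular neighbourhoods, it does not change the isotopy class of $W_0(f)$.

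\begin{lemma}\label{lem:handle}
Suppose that $W_1\subset X$ is obtained from $W_0$ by attaching a handle of index $k$, where $1\leq k\leq 2n-3$. Then $W_1$ is isotopic to $W_0(f)$ for some admissible embedding $f$.
\end{lemma}

\begin{proof}
Put $m=2n-2-k\geq 1$ and write the handle as $D^k\times D^{m+2}$. After an isotopy, we may assume that near $Y$ the radial segments of the disks $D^k\times\{x\}$ are flow lines of $Z_\lambda$. Choose a round sphere $S^m$ in the interior of $D^{m+2}$, with hemispheres $D^m_\pm$. Let $D'\subset D^k$ be a slightly smaller concentric disk, and let
$$E=(D^k\times S^m)\setminus\Int(D'\times D^m_-),$$
with corners rounded. This is a cobordism from $C=S^{k-1}\times S^m$ to a sphere. It is connected because $m\geq1$, and its inclusion $f$ is admissible.

The manifold $E$ is the union of a collar of $C$ with $D'\times D^m_+$. Adding the thickened collar to $W_0$ does not change the isotopy class of $W_0$. The rest of the tube is the $k$-handle $D'\times(D^m_+\times D^2)$, whose core extends through the collar to a disk $D^k\times\{x\}$. Thus $W_0(f)$ and $W_1$ are both isotopic to a regular neighbourhood of $W_0\cup(D^k\times\{x\})$.
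\end{proof}

\begin{prop}\label{prop:convex}
Let $f:E\to X$ be admissible. Suppose that $f^*\lambda=\mu+dg$, where $\mu$ is a Liouville form on $E$ and $g$ vanishes near $C$. Then the tube can be chosen so that $W_0(f)$ is a Liouville subdomain of $(X,\lambda)$.
\end{prop}

\begin{proof}
Near $C$ we have $\mu=e^s\alpha_C$, where $\alpha_C=(f|_C)^*\alpha$. Since $d\mu$ is symplectic, $\alpha_C$ is a contact form. For small $\delta>0$, prolong $E$ to
$$E'=([-\delta,0]\times C)\cup E,$$
and extend $f$, $\mu$ and $g$ by $f(s,c)=(s,f(c))$, $\mu=e^s\alpha_C$ and $g=0$.

The symplectic normal bundle of $f(E')$ has rank two and is trivial as a real bundle, so it is symplectically trivial. Fix a trivialization. Along $C$ it trivializes the symplectic normal bundle of the contact submanifold $f(C)\subset Y$. By the contact neighbourhood theorem \cite[Theorem 2.5.15]{Gei08}, $f|_C$ extends to a contactomorphism from a neighbourhood of $C\times\{0\}$ in $(C\times\CC,\ker(\alpha_C+\lambda_0))$ to an open subset of $Y$, inducing this trivialization up to homotopy.

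A contactomorphism lifts to a map of symplectizations which preserves their primitives. Rescaling the $\CC$ factor by $e^{s/2}$ identifies the symplectization of $C\times\CC$ with $(\RR\times C\times\CC,\ e^s\alpha_C+\lambda_0)$. We therefore get an embedding $\Psi$ of a neighbourhood of $[-\delta,\delta]\times C\times\{0\}$ into $X$ which extends $f$ and satisfies
$$\Psi^*\lambda=\mu+\lambda_0.$$
By the relative symplectic neighbourhood theorem, after decreasing $\delta$ we can extend $\Psi$ to a symplectic embedding
$$\Psi:(E'\times D_\epsilon,\ d\mu+d\lambda_0)\to(X,\omega)$$
which equals $f$ on $E'\times\{0\}$, for some $\epsilon>0$.

The form $\Psi^*\lambda-\mu-\lambda_0$ is closed, vanishes over $[-\delta,\delta]\times C$, and restricts to $dg$ on $E'\times\{0\}$. Hence it is the differential of a function which extends $g$ and vanishes over $[-\delta,\delta]\times C$. For small $\epsilon$, the rest of the tube is at positive distance from $W_0$. So this function is $G\circ\Psi$ for a compactly supported $G:X\to\RR$ which vanishes near $W_0$.

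Let $\lambda'=\lambda-dG$. Near $W_0$ we have $Z_{\lambda'}=Z_\lambda$, and on the tube we have
$$Z_{\lambda'}=Z_\mu+\tfrac12(u\,\partial_u+v\,\partial_v).$$
This vector field points out of the tube along the faces $E'\times\partial D_\epsilon$ and $\partial_+E\times D_\epsilon$. For small $\epsilon$, the remaining face $\{-\delta\}\times C\times D_\epsilon$ lies in the interior of $W_0$, and $E'\times\partial D_\epsilon$ is transverse to $Y$. Thus $Z_{\lambda'}$ points outward along every face of $W_0\cup\Psi(E'\times D_\epsilon)$.

Near a corner, this union has the form $\{\max(\phi_1,\phi_2)\leq0\}$ or $\{\min(\phi_1,\phi_2)\leq0\}$, where $d\phi_i(Z_{\lambda'})>0$. The differential of a regularized maximum or minimum is a convex combination of $d\phi_1$ and $d\phi_2$. Rounding the corners in this way gives a $\lambda'$-convex domain.
\end{proof}

In the next two sections we show that every admissible embedding satisfies the hypothesis of Proposition \ref{prop:convex} after an admissible isotopy.

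\section{Overtwisted ends and Liouville forms}\label{sec:overtwisted}

We begin by stating three theorems. An \emph{almost contact structure} on a $(2j-1)$-manifold $M$ is given by a $1$-form $a$ and a $2$-form $b$ with $a\wedge b^{j-1}\neq0$. Equivalently, $ds\wedge a+b$ is a nondegenerate form on $\RR\partial_s\oplus TM$. A contact form $a$ gives the pair $(a,da)$. We call a contact structure overtwisted if it is overtwisted on every component.

\begin{thm}[\cite{Eli89,BEM15}]\label{thm:BEM}
On a closed manifold of dimension at least $3$, every almost contact structure is homotopic to an overtwisted contact structure.
\end{thm}

A \emph{tangential homotopy} of an embedding $f:M\to N$ is a homotopy $F_t:TM\to TN$, $t\in[0,1]$, of fibrewise injective bundle maps covering $f$, with $F_0=df$. If $(M,\xi_M)$ and $(N,\xi_N)$ are contact manifolds, then $(f,F_t)$ is a \emph{formal isocontact embedding} when $F_1^{-1}(\xi_N)=\xi_M$ and $F_1$ preserves the coorientations and the conformal symplectic structures of the contact hyperplanes.

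\begin{thm}[\cite{CPP21}]\label{thm:CPP}
Let $(M,\xi_M)$ and $(N,\xi_N)$ be contact manifolds, with $M$ closed and $\dim N=\dim M+2\geq5$. Every formal isocontact embedding of $M$ in $N$ is joined, by a path of formal isocontact embeddings, to an isocontact embedding with its constant tangential homotopy.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{EM23}}]\label{thm:EM}
Let $E$ be a cobordism of dimension at least $4$, and let $\eta$ be a nondegenerate $2$-form on $E$. Suppose that $\eta=d(e^s\alpha_-)$ on a collar $[0,\epsilon)\times C$ and $\eta=d(e^s\alpha_+)$ on a collar $(-\epsilon,0]\times\partial_+E$, where $\xi_\pm=\ker\alpha_\pm$ are overtwisted. Then there is a Liouville form $\mu$ on $E$ which induces $\xi_\pm$ on the boundary. Moreover, $d\mu$ is homotopic to $\eta$ through nondegenerate forms whose restrictions to $\xi_\pm$ are positive multiples of $d\alpha_\pm|_{\xi_\pm}$.
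\end{thm}

There is no restriction on the handles of $E$ in Theorem \ref{thm:EM}. We first check that the formal data needed to apply these theorems always exist. Along $C$ we use the splittings $TE=\RR\partial_s\oplus TC$ and $TX=\RR\partial_s\oplus TY$.

\begin{lemma}\label{lem:formal}
Let $f:E\to X$ be admissible. There are an overtwisted contact structure on $C$ and a tangential homotopy $F_t$ of $f$ such that:
\begin{enumerate}
\item $F_1^*\omega$ is nondegenerate, and
\item along $C$ we have $F_t={\id}\oplus F^C_t$, where $(f|_C,F^C_t)$ is a formal isocontact embedding of $C$ in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use a trivialization of the normal bundle to write $f^*TX=TE\oplus\RR^2$, with the summand $\RR^2$ tangent to $Y$ along $C$. Orient $E$ so that this sum has the symplectic orientation.

Let $\mathcal S_j\simeq SO(2j)/U(j)$ be the space of positively oriented nondegenerate $2$-forms on $\RR^{2j}$. The fibration
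$$SO(2n-2)/U(n-1)\longrightarrow SO(2n)/U(n)\longrightarrow S^{2n-2}$$
shows that the map $\mathcal S_{n-1}\to\mathcal S_n$ given by $\eta\mapsto\eta\oplus d\lambda_0$ is $(2n-3)$-connected. Since $E$ is connected and has boundary, it has the homotopy type of a complex of dimension at most $2n-3$. Hence there is a path $\omega_t$ of nondegenerate forms on the bundle $f^*TX$ with
$$\omega_0=\omega,\qquad \omega_1=\eta\oplus d\lambda_0,$$
for some nondegenerate form $\eta$ on $E$. Along $C$, the form $\eta$ is an almost contact structure. By Theorem \ref{thm:BEM} and homotopy extension, we can prolong the path so that $\eta=ds\wedge\alpha_C+d\alpha_C$ along $C$, where $\alpha_C$ is an overtwisted contact form.

We now lift $\omega_t$ to a path of automorphisms $A_t$ of $f^*TX$ with $A_0=\id$ and $A_t^*\omega=\omega_t$. The subgroup $1\times GL^+(2n-1)$ acts transitively on $\mathcal S_n$, since any two pairs $(a,b)$ with $a\wedge b^{n-1}>0$ are linearly equivalent. So we can first lift over $C$, using automorphisms which fix $\partial_s$ and preserve $TY$, and then extend the lift over $E$.

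Let $F_t=A_t\circ df$. Then $F_1^*\omega=\eta$, and along $C$ we have $F_t={\id}\oplus F^C_t$ with $F^C_t:TC\to TY$. There $\omega=ds\wedge\alpha+d\alpha$, so
$$(F^C_1)^*\alpha=\alpha_C,\qquad (F^C_1)^*d\alpha=d\alpha_C.$$
Thus $(f|_C,F^C_t)$ is a formal isocontact embedding.
\end{proof}

\begin{lemma}\label{lem:contact}
Let $f:E\to X$ be admissible. After an admissible isotopy, $(f|_C)^*\alpha$ is an overtwisted contact form, and $f$ has a tangential homotopy $F_t$ which is constant near $C$ and for which $F_1^*\omega$ is nondegenerate.
\end{lemma}

\begin{proof}
Start with the data of Lemma \ref{lem:formal}. Theorem \ref{thm:CPP} gives a path $(f_C^\tau,F^{C,\tau}_t)$, $\tau\in[0,1]$, of formal isocontact embeddings which starts at $(f|_C,F^C_t)$ and satisfies $F^{C,1}_t=df^1_C$. Write $f^\tau_C=\psi_\tau\circ f|_C$ for an isotopy $\psi_\tau$ of $Y$. Extend $\psi_\tau$ to $X$ by $(s,y)\mapsto(s,\psi_{\tau\chi(s)}(y))$, where $\chi$ is a cutoff function equal to $1$ near $s=0$. Composing with $f$ gives an admissible isotopy $f^\tau$.

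Next we extend the maps ${\id}\oplus F^{C,\tau}_t$ to fibrewise injective maps $F^\tau_t:TE\to TX$ covering $f^\tau$. On the side $\tau=0$ of the parameter square we take $F_t$, and on the side $t=0$ we take $df^\tau$. On the side $t=1$, the maps ${\id}\oplus F_1^{C,\tau}$ pull $\omega$ back to nondegenerate forms, by the formal isocontact condition. By homotopy extension, they extend over $E$ to a path which starts at $F_1$ and has the same property. The family is now defined over $C$ on the whole square, and over $E$ on three of its sides. A second application of homotopy extension completes it.

The embedding $f^1$ is isocontact on $C$, and its tangential homotopy $F^1_t$ equals $df^1$ along $C$. On a small collar, $F^1_t$ is therefore close to $df^1$, and $(f^1)^*\omega$ is nondegenerate. Linear interpolation in this collar makes $F^1_t$ equal to $df^1$ near $C$ and keeps $(F^1_1)^*\omega$ nondegenerate.
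\end{proof}

From now on, we call two nondegenerate $2$-forms on $E$ \emph{homotopic rel $C$} if they are joined by a path of nondegenerate forms which is constant near $C$.

\begin{prop}\label{prop:form}
Let $f$ and $F_t$ be as in the conclusion of Lemma \ref{lem:contact}. There is a Liouville form $\mu$ on $E$ such that $\mu=f^*\lambda$ near $C$ and $d\mu$ is homotopic to $F_1^*\omega$ rel $C$.
\end{prop}

\begin{proof}
Put $\alpha_C=(f|_C)^*\alpha$, $\xi_C=\ker\alpha_C$ and $\eta=F_1^*\omega$, so that $\eta=d(e^s\alpha_C)$ near $C$. By Theorem \ref{thm:BEM}, after a homotopy supported near $\partial_+E$ we have $\eta=d(e^s\alpha_+)$ near $\partial_+E$, with $\alpha_+$ overtwisted. Since $\dim E\geq4$, Theorem \ref{thm:EM} gives a Liouville form $\mu$. It remains to normalize it near $C$.

We have $\mu|_C=h\alpha_C$ for a positive function $h$. Multiply $\mu$ by a constant so that $h>1$, and glue to $C$ the region $\{0\leq s\leq\log h\}$ of the symplectization $(\RR\times C,e^s\alpha_C)$. Identify the result with $E$ by a diffeomorphism which is the identity outside a collar and matches the coordinates $(s,c)$ near $s=0$. Then $\mu=e^s\alpha_C=f^*\lambda$ near $C$.

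These changes can be made through Liouville forms inducing $\xi_C$. So $d\mu$ is still joined to $\eta$ by nondegenerate forms which restrict to positive multiples of $d\alpha_C$ on $\xi_C$. At a point of $C$, such a form with the given orientation is determined by the multiple, by the symplectic complement of $\xi_C$, and by a positive area form on this complement. Each choice is contractible. The two ends of the path agree near $C$, so we can deform the path, keeping its ends fixed, until it is constant near $C$.
\end{proof}

\section{Embedding the cobordism}\label{sec:embedding}

In this section we move $E$ so that $\lambda$ restricts to $\mu$, up to an exact form. This is a relative version of Gromov's $h$-principle for isosymplectic embeddings of open manifolds in codimension two \cite[Section 3.4.2]{Gro86}. Since we need to control primitives and a neighbourhood of $C$, we give the argument, following \cite[Section 12.1]{EM02}.

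We use two standard results of Gromov in their relative forms.

\begin{thm}[{\cite[Section 4.4]{EM02}}]\label{thm:directed}
Let $F_t$ be a tangential homotopy of an embedding $f:E\to X$ which is constant near a closed set $A\subset E$, and let $K\subset E$ be a compact polyhedron of positive codimension. Then there are a diffeotopy $h_t$ of $E$, a neighbourhood $O$ of $A\cup h_1(K)$, and an isotopy of embeddings $f_t:O\to X$ starting at $f|_O$, with the following properties. Both $h_t$ and $f_t$ are constant near $A$ and arbitrarily $C^0$-small, and the planes $df_t(T_xE)$ are arbitrarily close to $F_t(T_xE)$ for all $x\in O$ and $t\in[0,1]$.
\end{thm}

\begin{thm}[{\cite[Sections 7.2 and 10.2]{EM02}}]\label{thm:forms}
Let $\beta_0$ and $\beta_1$ be $1$-forms on a cobordism $E$ which agree near $C$. Suppose that $d\beta_0$ and $d\beta_1$ are nondegenerate and homotopic rel $C$. Then there is a smooth path $\beta_t$ from $\beta_0$ to $\beta_1$, constant near $C$, such that every $d\beta_t$ is nondegenerate.
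\end{thm}

Theorem \ref{thm:forms} is the one-parameter $h$-principle on open manifolds for the open, diffeomorphism invariant condition that $d\beta$ is nondegenerate. Its relative form applies because $E\setminus C$ is connected and meets $\partial_+E$.

The remaining ingredient is Gromov's symplectic version of the Nash twist.

\begin{lemma}\label{lem:twist}
Let $f:E\to X$ be admissible with $f^*\omega$ nondegenerate. Let $O\subset E$ be a coordinate ball or half-ball whose closure misses $C$, and let $r,y$ be smooth functions on $O$, with $r$ compactly supported. Then there is an admissible isotopy, supported in $O$, from $f$ to an embedding $f'$ with
$$(f')^*\lambda=f^*\lambda+r^2dy+dg,$$
where $g$ is supported in $O$.
\end{lemma}

\begin{proof}
Shrink $O$ slightly, keeping the support of $r$ inside it. The symplectic neighbourhood theorem extends $f|_O$ to a symplectic embedding
$$\Psi:(O\times D_\epsilon,\ f^*\omega+d\lambda_0)\to X$$
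whose image misses $W_0$ and $f(E\setminus O)$. We have $\Psi^*\lambda=f^*\lambda+\lambda_0+dH$ for a function $H$ which vanishes on $O\times\{0\}$.

For $\nu$ large, the function
$$w=\sqrt{2/\nu}\;r\,e^{i\nu y}$$
takes values in $D_\epsilon$, and $w^*\lambda_0=r^2dy$. The maps $x\mapsto\Psi(x,\tau w(x))$, $\tau\in[0,1]$, extended by $f$ outside $O$, form an admissible isotopy. Its endpoint has the required property with $g(x)=H(x,w(x))$.
\end{proof}

\begin{prop}\label{prop:embed}
Let $f:E\to X$ be admissible. After an admissible isotopy, $f^*\lambda=\mu+dg$, where $\mu$ is a Liouville form on $E$ and $g$ vanishes near $C$.
\end{prop}

\begin{proof}
We may assume that $f$ and $F_t$ are as in Lemma \ref{lem:contact}. Let $\mu$ be the form given by Proposition \ref{prop:form}. All further isotopies are constant near $C$.

\textbf{Step 1: we make the embedding symplectic.} Let $A$ be a closed collar of $C$ near which $F_t$ is constant. Since $E$ is connected and $\partial_+E\neq\emptyset$, it is built from $A$ by attaching handles of index less than $\dim E$. So there is a polyhedron $K$ of positive codimension such that $E$ can be compressed into any neighbourhood of $A\cup K$, by an isotopy of embeddings $E\to E$ which is constant near $C$.

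Apply Theorem \ref{thm:directed}. Projecting $df_t(TO)$ to the nearby planes $F_t(TO)$ defines automorphisms $B_t$ of $TO$ such that $df_t\circ B_t^{-1}$ is close to $F_t$. They satisfy $B_0=\id$, and $B_t=\id$ near $A$. If the approximation is good enough, then $(df_1\circ B_1^{-1})^*\omega$ is nondegenerate and linearly homotopic to $F_1^*\omega$. Using the path $B_t$, we see that $f_1^*\omega$ is nondegenerate and homotopic to $F_1^*\omega$ on $O$, rel $C$.

Let $\kappa:E\to O$ be the result of compressing $E$ close to $A\cup K$ and then applying $h_1$. The embedding $f_1\circ\kappa$ is isotopic to $f$. The isotopy is admissible, because $f_t$ is constant near $A$ and $C^0$-small. Since $\kappa$ is isotopic to the identity, $(f_1\circ\kappa)^*\omega$ is homotopic to $F_1^*\omega$, and hence to $d\mu$, rel $C$. We rename $f_1\circ\kappa$ as $f$.

\textbf{Step 2: we write $\mu-f^*\lambda$ as a sum of small twists.} Theorem \ref{thm:forms} gives a path $\beta_t$ from $f^*\lambda$ to $\mu$, constant near $C$, with each $d\beta_t$ nondegenerate. Choose finitely many coordinate balls or half-balls $O_i$, whose closures miss $C$ and lie in larger charts, with coordinates $x_{ij}$. Choose functions $\chi_i$ compactly supported in $O_i$ such that $\sum\chi_i^2=1$ on the support of every $\beta_t-\beta_0$.

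Let $\delta=1/N$ for a positive integer $N$. For $t\in\{0,\delta,\dots,1-\delta\}$ we have
$$\beta_{t+\delta}-\beta_t=\sum_{i,j}\chi_i^2\,b_{ij}\,dx_{ij},\qquad \|b_{ij}\|_{C^1}\leq L\delta,$$
where $L>0$ is independent of $t$ and $N$. Each summand is a sum of two forms of the type $r^2dy$ with $r$ smooth:
$$\chi_i^2\,b_{ij}\,dx_{ij}=\Bigl(\chi_i\sqrt{2L\delta+b_{ij}}\Bigr)^2dx_{ij}+\Bigl(\chi_i\sqrt{2L\delta}\Bigr)^2d(-x_{ij}).$$
These forms have $C^1$-norm $O(\delta)$, and for a given $t$ their number does not depend on $N$. So if $N$ is large, then adding any subset of them to $\beta_t$ gives a form with nondegenerate differential. Listing the terms in order of increasing $t$, we obtain
$$\mu=f^*\lambda+\sum_{l=1}^{q} r_l^2\,dy_l,$$
where $f^*\lambda+\sum_{l\leq l_0}r_l^2\,dy_l$ has nondegenerate differential for every $l_0\leq q$.

\textbf{Step 3: we perform the twists.} Apply Lemma \ref{lem:twist} to the terms $r_l^2\,dy_l$ in turn. By Step 2, the embedding is symplectic after each twist, so the lemma applies again. The exact terms which appear are differentials of functions vanishing near $C$. The last embedding has the required property.
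\end{proof}

\section{The Main Theorem}\label{sec:main}

We first combine the previous sections, one handle at a time.

\begin{restatehandles}
Let $(X,d\lambda)$ be an exact symplectic manifold of dimension $2n\geq 6$, and let $W\subset X$ be a domain which has a handle decomposition with all indices at most $2n-3$. Then $W$ is isotopic to a Liouville subdomain of $(X,\lambda)$.
\end{restatehandles}

\begin{proof}
We use induction on the number of handles, starting from the empty domain. Write $W=W_0\cup h$, where $h$ is the last handle and has index $k$. By induction, we may move $W$ by an ambient isotopy, and add to $\lambda$ the differential of a compactly supported function, so that $W_0$ is $\lambda$-convex.

If $k=0$, shrink $h$ to a round ball in a Darboux chart. Near this ball, $\lambda$ differs from the radial primitive by the differential of a function. Cutting this function off away from $W_0$ shows that $W_0\cup h$ is a Liouville subdomain.

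If $1\leq k\leq 2n-3$, then by Lemma \ref{lem:handle}, $W$ is isotopic to $W_0(f)$ for an admissible embedding $f$. By Proposition \ref{prop:embed}, we can arrange that $f$ satisfies the hypothesis of Proposition \ref{prop:convex} without changing the isotopy class of $W_0(f)$. That proposition makes $W_0(f)$ a Liouville subdomain.
\end{proof}

The hypothesis on the handles is homotopy theoretic, by the following theorem of Wall.

\begin{thm}[\cite{Wal71}]\label{thm:Wall}
Let $W$ be a compact connected $d$-manifold with nonempty boundary. If $(W,\partial W)$ is $r$-connected and $r\leq d-4$, then $W$ is built from a collar of $\partial W$ by attaching handles of index greater than $r$. Dually, $W$ has a handle decomposition with all indices at most $d-r-1$.
\end{thm}

\begin{restatecriterion}
Let $W$ be a connected domain with nonempty boundary in a symplectic manifold $(X,\omega)$ of dimension at least $6$, and suppose that the pair $(W,\partial W)$ is $2$-connected. Then $\partial W$ is isotopic to a contact type hypersurface if and only if $\omega|_{\partial W}$ is exact.
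\end{restatecriterion}

\begin{proof}
The form $\omega$ is exact on any contact type hypersurface, and exactness is invariant under isotopy. Conversely, suppose that $\omega|_{\partial W}$ is exact. Since $H^2(W,\partial W;\RR)=0$, the form $\omega$ has a primitive on an open neighbourhood of $W$. Apply Theorem \ref{thm:Wall} with $r=2$, and then Theorem \ref{thm:handles} inside this neighbourhood.
\end{proof}

\begin{eg}
Let $Q\subset\RR^{2n}$, $n\geq3$, be a closed submanifold of codimension at least $3$. A Morse function on $Q$ gives its tubular neighbourhood a handle decomposition with indices at most $2n-3$. So the normal sphere bundle of $Q$ is isotopic to a hypersurface of restricted contact type. For instance, this realizes $T^{2n-3}\times S^2$.
\end{eg}

For a simply connected hypersurface in $\RR^{2n}$, the connectivity hypothesis holds automatically. This gives the main theorem.

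\begin{restatemain}
Let $n\geq 3$. Every closed simply connected hypersurface in $\RR^{2n}$ is smoothly isotopic to a hypersurface of restricted contact type. The same holds in the completion of any connected Weinstein domain of dimension $2n$.
\end{restatemain}

\begin{proof}
Let $X$ be the ambient manifold and let $Y$ be the hypersurface. Choose a Weinstein domain $X_0$ with completion $X$ which contains $Y$ in its interior. For $X=\RR^{2n}$ we take a large ball. The handles of $X_0$ have index at most $n\leq 2n-3$, so $(X_0,\partial X_0)$ is $2$-connected and $H_{2n-1}(X_0;\ZZ/2)=0$. Thus $Y$ bounds a connected domain $W\subset\Int X_0$. Let
$$V=X_0\setminus\Int W.$$
Then $V$ is connected and contains $\partial X_0$, so the maps $\pi_1(V)\to\pi_1(X_0)$ and $H_2(V)\to H_2(X_0)$ are onto.

Since $Y$ is simply connected, van Kampen's theorem gives $\pi_1(X_0)=\pi_1(W)*\pi_1(V)$. Hence $\pi_1(W)=1$ and $\pi_1(V)\cong\pi_1(X_0)$. In the exact sequence
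$$H_2(V)\longrightarrow H_2(X_0)\longrightarrow H_2(X_0,V)\longrightarrow H_1(V)\longrightarrow H_1(X_0),$$
the first map is onto and the last is injective. By excision,
$$H_2(W,Y)\cong H_2(X_0,V)=0.$$
Both $W$ and $Y$ are simply connected, so the relative Hurewicz theorem shows that $(W,Y)$ is $2$-connected.

By Theorem \ref{thm:Wall}, $W$ has a handle decomposition with indices at most $2n-3$. By Theorem \ref{thm:handles}, it is isotopic to a Liouville subdomain of $X$. The boundary of this subdomain is of restricted contact type and is isotopic to $Y$.
\end{proof}

We finish with examples for which handles of index $2n-3$ cannot be avoided. The obstruction to Stein fillings that we use is a cup product argument of the kind found in \cite{Pop08}. See \cite{BCS14} for the general theory of such obstructions.

\begin{restatefamily}
For every $n\geq 4$ there are infinitely many pairwise non-homeomorphic simply connected hypersurfaces of restricted contact type in $\RR^{2n}$ whose underlying manifolds admit no Stein fillable contact structure.
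\end{restatefamily}

\begin{proof}
Let $p$ be a prime, and write $S^6=(S^2\times D^4)\cup(D^3\times S^3)$. Attach to $S^2\times D^4$ a $3$-handle whose core is a boundary connected sum of $p$ parallel, coherently oriented disks $D^3\times\{x\}$. The resulting domain $A_p$ is simply connected, and its only nonzero reduced homology group is $H_2(A_p)=\ZZ/p$. Its handles have index at most $3$, so $M_p=\partial A_p$ is simply connected. The Mayer--Vietoris sequence and Alexander duality give
$$H_2(M_p)\cong H_2(A_p)\oplus H^3(A_p)\cong(\ZZ/p)^2.$$
Removing a point from $S^6$, we regard $M_p$ as a hypersurface in $\RR^6$.

If $M\subset\RR^{j-1}\times(0,\infty)$ is a closed hypersurface, then
$$\{(x,y)\in\RR^{j-1}\times\RR^3:(x,|y|)\in M\}$$
is a hypersurface in $\RR^{j+2}$ diffeomorphic to $M\times S^2$. Therefore
$$Y_p=M_p\times(S^2)^{n-3}$$
embeds in $\RR^{2n}$, and by Theorem \ref{thm:main} it embeds with restricted contact type. The torsion in $H_2$ distinguishes the manifolds $Y_p$ from one another.

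Now take coefficients in $\ZZ/p$. Since $H_2(M_p;\ZZ)=(\ZZ/p)^2$, the Bockstein $\beta:H^2(M_p)\to H^3(M_p)$ is an isomorphism. By Poincar\'e duality, there are $x,y\in H^2(M_p)$ with $x\cup\beta y\neq0$. Let $z_1,\dots,z_{n-3}\in H^2(Y_p)$ be generators coming from the sphere factors. Then the class
$$\theta=x\cup\beta y\cup z_1\cup\dots\cup z_{n-3}\in H^{2n-1}(Y_p)$$
is nonzero on the fundamental class.

Suppose that $Y_p$ bounds a compact oriented manifold $V$ with handles of index at most $2n-4$. Then $H^3(V,Y_p)\cong H_{2n-3}(V)=0$, so every class in $H^2(Y_p)$ extends over $V$. Hence $\theta$ extends over $V$, which is impossible because the fundamental class of $Y_p$ vanishes in $V$. A Stein filling would have handles of index at most $n\leq 2n-4$, so there is none.
\end{proof}

\begin{remark}\label{remark:top}
Theorem \ref{thm:handles} cannot be extended to index $2n-1$. By Stokes' theorem, a Liouville subdomain of $\RR^{2n}$ has no bounded complementary component, so a spherical shell is a counterexample. For index $2n-2$ our proof does not apply. The core would itself have codimension two and would form a component of $E$ with no upper end, and Stokes' theorem rules out a Liouville form on it. For $n=2$ the statement with index $2n-2$ is false \cite{MT22}. For $n\geq3$ we do not know whether it holds. If it does, then every closed connected hypersurface in $\RR^{2n}$ is isotopic to one of restricted contact type.
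\end{remark}

\end{document}
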